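\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{introtheorem}{Theorem}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\newtheorem*{hypothesis*}{Hypothesis}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ind}{\operatorname{Ind}}
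\newcommand{\Prim}{\operatorname{Prim}}
\newcommand{\s}[1]{\langle #1\rangle}

\begin{document}

\title[Tempered Fredholm representations]{Tempered Fredholm representations of almost connected groups and Kasparov's hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 19K35; Secondary 22D25, 22E46}
\keywords{Gamma element, Tempered representations, Equivariant $KK$-theory}
\maketitle

\begin{abstract}
We prove Kasparov's hypothesis: for every second countable almost connected group $G$, restriction to a maximal compact subgroup $K$ is an isomorphism from the ring $R_r(G)$ of tempered Fredholm representations onto $R(K)$. As a corollary, every tempered Fredholm representation of $K$-index one represents the gamma element. The proof uses a noncommutative compactification of the dual of $G$, modelled on the variety of complete skew forms.
\end{abstract}

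\tableofcontents

\section*{Introduction}

Let $G$ be a second countable almost connected group and $K$ a maximal compact subgroup. A Fredholm representation of $G$ consists of two unitary representations and an operator $F$ between them which is unitary and equivariant modulo compact operators. The homotopy classes of these form Kasparov's ring $R(G)=KK^G(\C,\C)$. This ring contains an idempotent $\gamma$, and restriction identifies $\gamma R(G)$ with the representation ring $R(K)$ \cite{Kas88}.

The complement $(1-\gamma)R(G)$ vanishes for amenable groups, for $\mathrm{SO}_0(n,1)$ and for $\mathrm{SU}(n,1)$ \cite{Kas88,Kas84,JK}. It does not vanish for $\mathrm{Sp}(n,1)$, $n\geq2$, or for simple groups of higher rank. These groups have property (T), and the multiplicity of the trivial representation distinguishes $1$ from $\gamma$. This obstruction comes from a representation which is not tempered, that is, not weakly contained in the regular representation. Define $R_r(G)$ like $R(G)$, but allow only tempered representations, in cycles and in homotopies. Kasparov proposed that no obstruction then remains.

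\begin{hypothesis*}[{\cite[Section 5.11]{Kas85}, as stated in \cite{JN}}]
Restriction $R_r(G)\to R(K)$ is an isomorphism for every almost connected group $G$.
\end{hypothesis*}

Julg and Nishikawa \cite{JN} recall this hypothesis in connection with Julg's program \cite{Julg} for the Baum--Connes conjecture with coefficients for $\mathrm{Sp}(n,1)$, and leave its validity open. That program needs the equality $\gamma_r=\gamma$ for one tempered class $\gamma_r$, built from the BGG complex. Gimperlein and Goffeng \cite{GG} have since proved the commutator estimate for Poisson transforms to which this equality had been reduced. In higher rank, Yuncken \cite{Yun} constructed $\gamma$ from the BGG complex for $\mathrm{SL}(3,\C)$. These results concern particular cycles. To our knowledge, the hypothesis was not known for any noncompact group with property (T). We prove it in general.

\begin{introtheorem}(See Theorem \ref{thm_main}) For every second countable almost connected group $G$, restriction is a ring isomorphism $R_r(G)\cong R(K)$.
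\end{introtheorem}

\begin{introcorollary}(See Corollary \ref{cor_main}) The map $R_r(G)\to R(G)$ is injective with image $\gamma R(G)$. Every tempered Fredholm representation of $K$-index one represents $\gamma$.
\end{introcorollary}

In particular, we obtain a proof of $\gamma_r=\gamma$ \cite[Conjecture 1]{Julg} which uses no Poisson transform.

We use the Connes--Kasparov isomorphism \cite{CEN}, but its validity for $G$ alone does not suffice. Compactness of $gFg^{-1}-F$ is a condition which is uniform over the dual of $G$, and it constrains $F$ at infinity in $\g^*$. Near a singular direction one meets the representation theory of its stabilizer, which may again have property (T), and this repeats at several scales.

We treat all scales at once. Given a representation $\pi$, we take the exterior powers of the operator-valued two-form $d\pi([\cdot,\cdot])$ and the projections onto their graphs. These generate a $C^*$-algebra which quantizes the closure of $\g^*$ in a variety of complete skew forms (see \cite{Tha} for the classical variety). Its strata are bundles of twisted group algebras of certain groups $H$. The essential point is that the stabilizer of a point in the base is amenable modulo $H$. The Connes--Kasparov isomorphism for all these groups $H$ then gives the theorem. The first step of this compactification is essentially the pseudodifferential extension of a group $C^*$-algebra \cite{Baaj}. Other borrowed ideas are credited where they occur.

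We end the introduction with the relation to the Baum--Connes conjecture with coefficients. Julg's program has two parts: identifying a tempered cycle with $\gamma$, and joining it to $1$ through representations of slow exponential growth, which is the subject of \cite{JN}. Our theorem settles the first part for every tempered cycle of $K$-index one, in every rank. The second part is obstructed in higher rank by strong property (T) \cite{Laf}, and we make no claim about the conjecture with coefficients there.

\section{Preliminaries}

Groups are second countable and locally compact. A $G$-algebra is a separable $C^*$-algebra with a continuous action. Tensor products of $C^*$-algebras and crossed products $\rtimes$ are maximal; $\rtimes_r$ is the reduced crossed product. An element is \emph{$G$-continuous}, or \emph{smooth}, if its orbit map is so in norm. We freely use that a dense invariant subspace of smooth vectors is dense in the $C^\infty$ topology \cite{Pou}. The operator $F$ of a Fredholm representation is $G$-continuous. A homotopy in $R_r(G)$ is a Kasparov cycle over $C[0,1]$ with tempered fibres.

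We use the following results.
\begin{enumerate}
\item[(F1)] For almost connected $G$, the element $\gamma=\gamma_G$ is represented on the $L^2$-forms on $G/K$. It restricts to $1\in R(K)$, and it factors through $C_0(T^*(G/K))$, an algebra induced from $K$. Restriction $R(G)\to R(K)$ is onto \cite[\S5]{Kas88}.
\item[(F2)] A homomorphism of almost connected groups with amenable kernel and closed image pulls $\gamma$ back to $\gamma$. In particular, $\gamma=1$ for amenable groups \cite[\S5]{Kas88}.
\item[(F3)] For any action of an almost connected group $G$ on $M_n(\C)$, the element $\gamma$ acts as the identity on $K_*(M_n(\C)\rtimes_rG)$ \cite[Theorem 1.2]{CEN}.
\item[(F4)] For a compact Lie group $K'$, every type I $K'$-algebra lies in the localizing subcategory of $KK^{K'}$ generated by the algebras $\Ind_{K''}^{K'}M_n(\C)$, where $K''\subset K'$ is closed and acts on $M_n(\C)$ \cite[Theorem 3.10]{DEM}.
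\item[(F5)] A connected Lie group which is locally isomorphic to a real algebraic group is of type I \cite{Dix,Puk}. This applies whenever the radical is nilpotent.
\end{enumerate}

For equivariant $E$-theory we follow \cite{GHT}. Put $S=C_0(0,1)$, $\cH_G=L^2(G)\otimes\ell^2$ and $\cK_G=\cK(\cH_G)$. Let $\fA(D)$ be the algebra of $G$-continuous elements of $C_b([1,\infty),D)$, modulo $C_0([1,\infty),D)$. The group $E^G(A,D)$ consists of the homotopy classes of equivariant homomorphisms $S\otimes A\otimes\cK_G\to\fA(S\otimes D\otimes\cK_G)$. We call a $G$-algebra $M$ \emph{null} if $E^G(M,M)=0$. Nullity is preserved by extensions, retracts, tensor products with other $G$-algebras, exterior equivalence, induction, and pull-back along group homomorphisms.

From now on $G$ is almost connected. We attach to it an algebraic group $L$. By the local splitting theorem \cite{Iwa,Glu}, there is a compact normal subgroup $G_c$ with Lie quotient and with the following property. If $\g_1$ is the Lie algebra of $G/G_c$, the natural map from the simply connected group of $\g_1$ to $G/G_c$ lifts to a homomorphism $\iota$ into the centralizer of $G_c$. (If $G$ is a Lie group, take $G_c=1$.)

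Put $\g=[\g_1,\g_1]$ and let $\widetilde G$ be its simply connected group. Let $L\subset\mathrm{Aut}(\g)$ be the real Zariski closure of the image of $G$, and write $g\mapsto l_g$ for the map $G\to L$. By Chevalley's theorem,
\begin{equation}\label{eq_L}
[\fl,\fl]=\ad\g.
\end{equation}
Two lifts $\iota$ differ by a homomorphism into the centre of $G_c$, so they agree on $\widetilde G$. Hence
\begin{equation}\label{eq_cross}
g\,\iota(k)\,g^{-1}=\iota(l_g(k))\qquad(g\in G,\ k\in\widetilde G).
\end{equation}

Let $\overline L$ be the quotient of $L$ by its connected radical. The map $G\to\overline L$ has open image and amenable kernel. By (F2), $\gamma_L$ pulls back to $\gamma_G$. Let $X$ be the quotient of $\overline L$ by the solvable factor of an Iwasawa decomposition. It is a compact space on which both $L$ and $G$ act amenably.

Let $B$ be the universal unital $C^*$-algebra generated by a unital completely positive (u.c.p.) map $\varphi_B\colon C(X)\to B$, as in \cite{KW}. It is an $L$-algebra. For any compact subgroup, $B$ is equivariantly homotopy equivalent to $\C$: join $\varphi_B$ linearly to an invariant state.

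For a group acting amenably on $X$, a unitary representation on $\cH$ is tempered if and only if there is an equivariant u.c.p.\ map $C(X)\to\cB(\cH)$. Indeed, if it is tempered, extend it from the reduced group algebra to the crossed product of $C(X)$ by Arveson's theorem, and pass to multipliers. The converse follows from Stinespring's dilation and amenability.

\section{Main result}

\begin{theorem}\label{thm_main}
Let $G$ be a second countable almost connected group with maximal compact subgroup $K$. Then restriction $R_r(G)\to R(K)$ is a ring isomorphism.
\end{theorem}

\begin{corollary}\label{cor_main}
The ring $R_r(G)$ has unit $\gamma$, and $R_r(G)\to R(G)$ is an isomorphism onto $\gamma R(G)$. A tempered Fredholm representation whose $K$-index is $1$ is homotopic to $\gamma$ through tempered Fredholm representations.
\end{corollary}

\begin{proof}
The class $\gamma$ is tempered and restricts to $1$. By the theorem it is the unit of $R_r(G)$, and it is the only class which restricts to $1$. Thus $R_r(G)$ maps into $\gamma R(G)$, and restriction identifies both rings with $R(K)$.
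\end{proof}

\section{Some reduction}

Surjectivity in Theorem \ref{thm_main} follows from (F1), since $\gamma y$ is tempered for every $y\in R(G)$. We first reduce injectivity to a statement in $E$-theory. The swindle below is of the kind used for localization algebras, cf.\ \cite{DWW}.

\begin{lemma}\label{lem_E}
Let $x\in R_r(G)$ restrict to $0\in R(K)$. There are a tempered representation $\cH$ and an equivariant homomorphism $\psi\colon S\otimes B\to\fA(S\otimes\cK(\cH))$ such that:
\begin{enumerate}
\item[(a)] $[\psi]\in E^G(B,\C)$ restricts to $0$ in $E^K(B,\C)$;
\item[(b)] if $[\psi]=0$, then $x=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cH$ be tempered of infinite multiplicity, and write $\cK=\cK(\cH)$. For $D$ with trivial action put $\Phi_*(D)=K_*(\fA(D\otimes\cK)^G)$. This functor is stable and has long exact sequences for semisplit extensions. By Higson's theorem \cite[Theorem 3.2.2]{Hig} it is homotopy invariant, so $\Phi_0(\C)\cong\Phi_1(S)$.

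Let $\mathfrak D$ consist of the $F\in\cB(\cH)$ for which $g\mapsto gFg^{-1}-F$ is a norm continuous map into $\cK$. Let $\mathfrak E$ consist of the $G$-continuous elements of $C_b([1,\infty),\mathfrak D)$ which are constant modulo $\cK$ and asymptotically invariant, taken modulo $C_0([1,\infty),\cK)$. An asymptotically invariant approximate unit of $\cK$ shows that
\[
0\to\fA(\cK)^G\to\mathfrak E\to\mathfrak D/\cK\to0
\]
is exact. We get $\partial\colon K_1(\mathfrak D/\cK)\to\Phi_1(S)$. Unitaries of $\mathfrak D/\cK$ are Fredholm representations, so we also have a homomorphism $K_1(\mathfrak D/\cK)\to R_r(G)$. Both maps are compatible with enlarging $\cH$.

The second map kills $\ker\partial$. Indeed, let $(F_t)$ be a unitary over $\mathfrak E$. The compact errors of $F_t$ tend to $0$ in norm. So $\bigoplus_{k\geq1}F_k$ is a tempered Fredholm representation, and $\bigoplus_{k\geq1}F_{k+s}$, $s\in[0,1]$, is a homotopy from it to $\bigoplus_{k\geq2}F_k$. Hence $[F_1]=0$.

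After adding degenerate cycles, $x$ comes from some $y\in K_1(\mathfrak D/\cK)$ for a suitable $\cH$. Represent $\partial y$ by an asymptotically invariant path $U$ of unitaries $U_t\in1+S\otimes\cK$. Choose an equivariant u.c.p.\ map $\varphi\colon C(X)\to\cB(\cH)$ and put
\[
\varphi_t=\sum_{k\in\Z}w_k(t)\,U_t^k\varphi(\cdot)U_t^{-k}.
\]
Here $w(t)$ is a continuous path of finitely supported probability measures with $\sum_k|w_k(t)-w_{k+1}(t)|\to0$. We let the supports grow so slowly that $\varphi_t$ is asymptotically equivariant. The unital homomorphisms $\rho_t\colon B\to C([0,1],\cB(\cH))$ defined by $\varphi_t$ are then asymptotically equivariant, and they asymptotically commute with $U_t$. Identify $S$ with $C_0(\T\setminus\{1\})$ and set $\psi_t(f\otimes b)=f(U_t)\rho_t(b)$.

(a) Since its $K$-index vanishes, $y$ is represented by a $K$-invariant unitary operator. So $\partial y$ vanishes in the analogue of $\Phi_1(S)$ for $K$. Now use that $\C\to B$ is a $K$-homotopy equivalence.

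(b) Amenability gives a continuous, asymptotically invariant path of unit vectors in the Hilbert module $C(X)\otimes\cH_G$. The Stinespring module $\mathcal E=C(X)\otimes_{\varphi_B}B$ has an invariant unit vector, and $\mathcal E\otimes\cH_G$ is an equivariant summand of $B\otimes\cH_G$ \cite{MP}. We thus get an asymptotically invariant path of unit vectors $\xi_s\in B\otimes\cH_G$.

If $[\psi]=0$, then $\psi\otimes\mathrm{id}_{\cK_G}$ is null-homotopic. Compose it with the asymptotic morphism $f\mapsto f\otimes|\xi_s\rangle\langle\xi_s|$. For $s(t)\to\infty$ slowly enough, the composite is $f\mapsto V_tf(U_t)V_t^*$, where $V_t=(\rho_t\otimes1)\xi_{s(t)}$ is an asymptotically invariant isometry from $\cH$ to $\cH\otimes\cH_G$. Enlarge $\cH$ to $\cH\oplus(\cH\otimes\cH_G)$. By homotopy invariance,
\[
\partial y=[U]=[VUV^*+1-VV^*]=0
\]
in $\Phi_1(S)$. Hence $x=0$.
\end{proof}

We now construct the compactification. Let $\Lambda=\bigoplus_i\Lambda^{2i}\g_\C^*$, a commutative algebra. Put $m=\lfloor\dim\g/2\rfloor+1$, and for $1\leq j\leq m$ let $\Lambda_j$ be the quotient of $\Lambda$ by the forms of degree $>2j$. Thus $\Lambda_m=\Lambda$. Fix an inner product on $\Lambda$ for which different degrees are orthogonal. Let
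\[
Z\in\Lambda^2\g^*\otimes\g
\]
be the Lie bracket. It is invariant under $L$.

Let $\pi$ be a unitary representation of $\widetilde G$ on $\cH$. Define $\Gamma_j\subset\Lambda_j\otimes\cH$ as the closure of
\[
\{\exp(i\,d\pi(Z))(1\otimes\xi)\mid\xi\in\cH^\infty\},
\]
and let $e_j$ be the projection onto $\Gamma_j$. Let $\Omega$ be the $C^*$-algebra generated by $1$ and the matrix entries of $e_1,\dots,e_m$ in the universal representation of $\widetilde G$. Every $\pi$ gives a representation of $\Omega$.

Replacing $\pi$ by $\pi\circ l$, for $l\in L$, replaces $\Gamma_j$ by $(l^{-1}\otimes1)\Gamma_j$. If $p$ is an idempotent, its range projection is $pp^*(1+(p-p^*)(p^*-p))^{-1}$. It follows that $\Omega$ is an $L$-algebra whose generators are smooth, and that it does not depend on the inner product. In each $\pi$, the element $\Ad k\in L$ acts on $\Omega$ as conjugation by $\pi(k)$.

For a smooth element $b$ of an algebra on which $\widetilde G$ acts, with derivations $\delta_\bullet$, put
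\[
\widehat b=\exp(i\delta_Z)(b).
\]
This element has coefficients in $\Lambda$, which act on $\Lambda_j$ by multiplication. The map $b\mapsto\widehat b$ is multiplicative, and $\widehat b-b$ raises degrees. If $b\in\cB(\cH)$ is smooth for conjugation by $\pi$, then $\exp(i\,d\pi(Z))\,b=\widehat b\,\exp(i\,d\pi(Z))$ on $\cH^\infty$. Hence
\begin{equation}\label{eq_rel}
(1-e_j)\,\widehat b\,e_j=0,\qquad\text{that is,}\qquad\widehat b\,\Gamma_j\subset\Gamma_j.
\end{equation}

For an $L$-algebra $A$ with unitization $A^+$, let $\Theta^+(A)$ be the quotient of the full unital free product of $A^+$ and $\Omega$ by the relations \eqref{eq_rel} for smooth $b\in A$. Let $\Theta(A)$ be the ideal generated by $A$. Both are $L$-algebras. By multiplicativity and density, \eqref{eq_rel} holds for all smooth $b\in\Theta^+(A)$.

\begin{lemma}\label{lem_lift}
Let $\cH$ be a unitary representation of $G$ and let $D$ have the trivial action. Every $G$-homomorphism $f\colon A\to\fA(D\otimes\cK(\cH))$ factors equivariantly through $A\to\Theta(A)$.
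\end{lemma}

\begin{proof}
The algebra $\Omega$ acts on $\cH$ through $\iota$, and this action is $G$-equivariant by \eqref{eq_cross}. So it acts on $\fA(D\otimes\cK(\cH))$ by constant multipliers. If $b\in A$ is a convolution by a function in $C_c^\infty(\widetilde G)$, then $f(b)$ has a $\widetilde G$-smooth lift, whose values satisfy \eqref{eq_rel}. By approximation, $f(b)$ satisfies \eqref{eq_rel} for every smooth $b$.
\end{proof}

Idempotents split in $KK^L$ \cite{MN}. We write $(1-\gamma_L)\C$ for the summand of $\C$ defined by $1-\gamma_L$. Theorem \ref{thm_main} now reduces to the following.

\begin{lemma}\label{lem_null}
If $A$ is $KK^L$-equivalent to $(1-\gamma_L)\C$, then the $L$-algebra $\Theta(A\otimes B)$ is null.
\end{lemma}

Indeed, let $x$ and $\psi$ be as in Lemma \ref{lem_E}. By (a) and (F1), $\gamma[\psi]=0$. Represent the inclusion of $(1-\gamma_L)\C$ in $\C$ by an $L$-homomorphism $\nu\colon A_0\to\fA(S\otimes\cK_L)$, where $A_0$ is a stabilized suspension of that summand. Put $A=S\otimes A_0$. The homomorphism
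\[
\psi\otimes\nu\colon A\otimes B\to\fA(S\otimes S\otimes\cK(\cH\otimes\cH_L))
\]
factors through $\Theta(A\otimes B)$ by Lemma \ref{lem_lift}. Its class in $E^G$ is therefore zero, which means $(1-\gamma)[\psi]=0$. So $[\psi]=0$, and $x=0$ by (b).

\section{Proof of Lemma \ref{lem_null}}

We need a fibrewise criterion for nullity. It is an equivariant $E$-theoretic relative of \cite{Dad} and of the continuous field argument in \cite{CEN}.

\begin{lemma}\label{lem_fibre}
Let $M$ be a $G'$-algebra, for any group $G'$. Let $\Prim M\to\Sigma$ be a continuous invariant map to a finite-dimensional separable metric space. If all fibres $M_t$ are null, then $M$ is null.
\end{lemma}

\begin{proof}
Embed $\Sigma$ in a cube. By induction on the number of coordinates, we may assume $\Sigma=[0,1]$. Replace $M$ by $S\otimes M\otimes\cK_{G'}$.

A \emph{contraction} is a continuous map $h\colon[0,1]\times M\to M$ with $h_0=\mathrm{id}$, $h_1=0$ and $h_s(0)=0$. Fix compact sets in $M$, $G'$ and $\C$, and $\epsilon>0$. Call $h$ \emph{good} if, on these sets, every $h_s$ satisfies the axioms of a contractive equivariant $*$-homomorphism with errors $<\epsilon$. We make one observation.

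\smallskip
$(*)$ Suppose that $h$ is good, and that $k$ is good for large enough compact sets and a small enough error. Then all $k_{s'}h_s$ satisfy the same estimates as $h_s$. So the families $k_{\theta s}h_s$ and $k_sh_{\theta s}$, $\theta\in[0,1]$, join $h$ to $k$ through good contractions.
\smallskip

A null algebra has good contractions for all data: lift an asymptotic null-homotopy by the Bartle--Graves theorem, take a large value of the parameter, and correct the endpoints linearly. Conversely, suppose good contractions exist for all data. Then $(*)$ joins a sequence of better and better ones into an asymptotic null-homotopy of the identity.

Let $\kappa\colon M_t\to M$ be a continuous section with $\kappa(0)=0$. A good contraction $h$ of $M_t$ lifts to the contraction
\[
a\mapsto\kappa(h_s(a_t))+(1-s)(a-\kappa(a_t))
\]
of $M$. By upper semicontinuity of the norm, its errors are $<\epsilon$ in all fibres near $t$. So we can divide $[0,1]$ into finitely many closed intervals, with a contraction that is good over each.

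At a common endpoint $t$, apply $(*)$ in the fibre over $t$, with $k$ lifted from $M_t$. This joins the two neighbouring contractions by a path which is good at $t$, and hence near $t$. We obtain a continuous family $h^t$ of contractions such that $h^t$ is good at $t$. Applying the diagonal homomorphism $C([0,1],M)\to M$ gives a good contraction of $M$.
\end{proof}

The next lemma describes $\Theta$. Its proof occupies the last section.

\begin{lemma}\label{lem_tech}
Let $A$ be any $L$-algebra. Then $\Theta(A\otimes B)$ has a finite filtration by invariant ideals, whose subquotients are $L$-algebras over real projective algebraic $L$-sets $Y_r$. Let $M$ be a nonzero fibre, at a point with stabilizer $N$. Then:
\begin{enumerate}
\item[(a)] $N$ has a closed connected normal subgroup $H$, with nilpotent radical, such that $N/H$ is amenable. There is a connected Lie group $\widetilde H$ with a surjection $\widetilde H\to H$, whose kernel $C$ is central. The conjugation action of $N$ on $H$ lifts to $\widetilde H$, with $H$ acting by conjugation.
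\item[(b)] There is a strictly continuous unitary representation $u$ of $\widetilde H$ in the multipliers of $M$ which implements the action of $H$. It satisfies $n\cdot u_k=u_{n(k)}$ for $n\in N$.
\item[(c)] There is a continuous $N$-map $(v,\chi)\colon\Prim M\to V\times\widehat C$, where $V$ is a finite-dimensional representation of $N$ and $\chi$ is given by $u|_C$. Put
\[
H_\chi=(\widetilde H\times\T)/\{(c,\chi(c)^{-1})\mid c\in C\}.
\]
If the fibre $M_{v,\chi}$ is nonzero, the maps from $A\otimes B$ and $\widetilde H$ identify it with the summand of $(A\otimes B)\rtimes H_\chi$ on which $\T$ acts by the identity character.
\end{enumerate}
\end{lemma}

These fibres are dealt with by the Connes--Kasparov isomorphism, in the following form.

\begin{lemma}\label{lem_CK}
Let $H'$ be a connected Lie group with nilpotent radical, acted on by a compact Lie group $K'$. Let $H'\rtimes K'\to L$ be a homomorphism with compact kernel and closed image. If $A$ is as in Lemma \ref{lem_null}, then $(A\otimes B)\rtimes H'$ is a null $K'$-algebra.
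\end{lemma}

\begin{proof}
Crossed products by $H'$ define functors $KK^L\to KK^{K'}$ \cite{CE}. We first show that $A\rtimes_rH'$ is null. It is a retract of $D=C_r^*(H')$, so by (F5) it lies in the subcategory of (F4). For $E=\Ind_{K''}^{K'}M_n(\C)$, Green's imprimitivity theorem, (F2) and (F3) give
\[
K^{K'}_*\big((A\rtimes_rH')\otimes E\big)\cong(1-\gamma)K_*\big(M_n(\C)\rtimes_r(H'\rtimes K'')\big)=0.
\]
By (F4), the left side vanishes for every type I algebra $E$. By Poincar\'e duality on $K'/K''$, each generator in (F4) has a dual of type I. So all $KK^{K'}$-groups from the generators to $A\rtimes_rH'$ vanish, and this algebra is zero in $KK^{K'}$.

The group $H'$ acts amenably on $X$. For any $L$-algebra $A_1$, Stinespring's dilation therefore gives a natural homomorphism
\[
\eta\colon A_1\rtimes_rH'\to(A_1\otimes B)\rtimes H'.
\]
It is natural for $KK^L$-morphisms too, since these are zigzags of homomorphisms \cite{MN}. It remains to show that $\eta$ is an $E^{K'}$-equivalence for $A_1=\C$, since it is then one for the retract $A$.

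As $D$ is nuclear, Arveson's theorem gives completely positive contractions $C(X)\rtimes H'\to D$ which converge to the identity on $D$. Average them over $K'$ and interpolate linearly. We get an equivariant completely positive contraction $\theta\colon C(X)\rtimes H'\to\fA(D)$ which is the identity on $D$. It is a $D$-bimodule map into $\fA_0=\overline{D\fA(D)D}$, and it extends to multipliers. Its restriction $\varphi$ to $C(X)$ is an $H'\rtimes K'$-equivariant u.c.p.\ map into the multipliers of $\fA_0$.

So $\varphi$ defines a homomorphism $\eta'\colon B\rtimes H'\to\fA(D)$ with $\eta'\eta=\mathrm{id}$. The maps $\eta\eta'$ and $\mathrm{id}$ are defined by the same representation of $H'$, together with the u.c.p.\ maps $\eta\varphi$ and $\varphi_B$. Convex combinations of these two maps give an equivariant homotopy.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_null}]
It suffices to treat each subquotient in Lemma \ref{lem_tech}. By Rosenlicht's theorem \cite{Ros} and noetherian induction, $Y_r$ has a finite filtration by closed invariant subsets whose strata have geometric quotients. On real points, a fibre of a quotient map is a finite union of $L$-orbits, each open in that fibre. By Lemma \ref{lem_fibre}, we may restrict to one orbit $L/N$. Over it the algebra is $\Ind_N^LM$ \cite{Ech}. So we must show that $M$ is a null $N$-algebra.

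Let $N_1\subset N$ be the preimage of a maximal compact subgroup of $N/H$. Since $\gamma_{N/H}=1$, the algebra $M$ is a retract of $M\otimes C_0(T^*(N/N_1))$, which is induced from $N_1$. So it suffices to show that $M$ is null over $N_1$.

The group $H$ acts trivially on $\Prim M$. Hence the map $(v,\chi)$ takes values in the $H$-fixed part of the manifold $V\times\widehat C$, on which the compact Lie group $N_1/H$ acts. The orbit space is metrizable and finite-dimensional. By Lemma \ref{lem_fibre} and induction again, it suffices to show that $M'=M_{v,\chi}$ is null over the stabilizer $N_2\subset N_1$ of $(v,\chi)$.

Write $N_2=HK'$ with $K'$ compact. The group $G'=H_\chi\rtimes K'$ maps onto $N_2$, with a compact kernel $K_0$. By Lemma \ref{lem_CK}, $M'$ is null over $K'$. It is therefore null for the action of $G'$ through $G'\to K'$. By Lemma \ref{lem_tech}(b), the cocycle $(h,k)\mapsto u_h$ makes this action exterior equivalent to the action through $G'\to N_2$.

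Finally, take $K_0$-fixed points in an asymptotic null-homotopy of $S\otimes M'\otimes\cK_{G'}$. Since $K_0$ is compact, we get an $N_2$-equivariant asymptotic null-homotopy of the fixed point algebra. That algebra has $S\otimes M'\otimes\cK_{N_2}$ as an invariant direct summand. So $M'$ is null over $N_2$.
\end{proof}

\section{Technical lemmas}

We prove Lemma \ref{lem_tech}. Until the last step, $A$ is an arbitrary $L$-algebra and $\Theta^+=\Theta^+(A)$. In any representation of $\Theta^+$ or of $\Omega$, we write $\Gamma_j$ for the range of $e_j$. We put $e=e_m$ and $\Gamma=\Gamma_m$. Truncation maps $\Gamma$ into $\Gamma_j$.

Choose a homogeneous orthonormal basis of $\Lambda$ which consists of real forms and contains $1$. A basis element $p$, of degree $|p|$, will also denote the corresponding coefficient of $\exp(iZ)$ in $U(\g_\C)$. This coefficient acts symmetrically in unitary representations. Write $Z_1,Z_2,\dots$ for copies of $Z$ in different tensor factors of $\Lambda$. From $e^{iZ_1}e^{iZ_2}=e^{i\ad Z_1}(e^{iZ_2})\,e^{iZ_1}$ and the invariance of $Z$ we get
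\begin{equation}\label{eq_comm}
pq-qp=\sum_{|q'|=|q|,\ |p'|<|p|}c^{q'p'}_{pq}\,q'p'.
\end{equation}
Hence the coordinates of any $w,w'\in\Gamma_j$ satisfy
\begin{equation}\label{eq_sym}
\s{w_p,w'_q}-\s{w_q,w'_p}=\sum c^{q'p'}_{pq}\s{w_{q'},w'_{p'}}.
\end{equation}
This is an identity in $\Omega$, so it holds in every representation of $\Omega$.

\begin{lemma}\label{lem_nonzero}
In every nonzero representation of $\Omega$, each $\Gamma_j$ is nonzero.
\end{lemma}

\begin{proof}
Rescaling the norm of $\Lambda^{2i}$ by $\epsilon^i$ makes the coefficients in \eqref{eq_comm} of size $O(\epsilon)$. Work in a unitary representation of $\widetilde G$, and let $p,q$ run over the basis of $\Lambda_j$. For a smooth vector $\xi$, put $\mu^2=\sum\|pq\xi\|^2$. Using \eqref{eq_comm} twice,
\[
\mu^2=\sum\s{pq\xi,qp\xi}+O(\epsilon)\mu^2=\Big\|\sum p^2\xi\Big\|^2+O(\epsilon)\mu^2.
\]
So $\mu\leq2\|\sum p^2\xi\|$ for small $\epsilon$.

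Let $\zeta$ be a smooth vector and put $\xi=(e_j)_{11}\zeta$. This vector is smooth, because $(e_j)_{11}$ is a smooth operator. We have $e_j(1\otimes\zeta)=(q\xi)_q$, and hence $\sum p^2\xi=\zeta$. Since $(qp\xi)_q\in\Gamma_j$ for each $p$,
\[
\|\zeta\|^2=\sum_p\s{(qp\xi)_q,\,e_j(p\otimes\zeta)}\leq2\|\zeta\|\Big(\sum_p\s{\zeta,(e_j)_{pp}\zeta}\Big)^{1/2}.
\]
Thus $\sum_p(e_j)_{pp}\geq1/4$ in $\Omega$.
\end{proof}

For $W=\Lambda_{j_1}\otimes\dots\otimes\Lambda_{j_k}$, define a smooth element $E_W\in\mathrm{End}(W)\otimes\Omega$ as follows. If $k=1$, put $E_W=e_{j_1}$. If $W=\Lambda_{j_1}\otimes W'$, put $E_W=\widehat{E_{W'}}\,e_{j_1}$, where the hat is taken entrywise and acts in the first factor. The next lemma transfers classical relations to $\Omega$.

\begin{lemma}\label{lem_transfer}
\begin{enumerate}
\item[(a)] Every linear relation among the products $p_1\cdots p_k\in U(\g_\C)$ holds for the coordinates $w_{p_1,\dots,p_k}$ of the vectors in the range of $E_W$, in every representation of $\Omega$.
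\item[(b)] There is $T\in\mathrm{End}(W)$ with the following properties. It lowers the degree in no factor, and $T-1$ raises the total degree. If $k=2$, then $T-1$ raises the degree in the first factor. If $\lambda\in W^*$ kills $e^{\xi(Z)}\otimes\dots\otimes e^{\xi(Z)}$ for all $\xi\in\g_\C^*$, then $\lambda TE_W=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) In a unitary representation of $\widetilde G$, we claim that the range of $E_W$ lies in the closure of the vectors $(p_1\cdots p_k\xi)$ with $\xi$ smooth. Indeed, $E_We^{iZ_1}\zeta=e^{iZ_1}E_{W'}\zeta$ for $\zeta\in W'\otimes\cH^\infty$. By induction, $E_{W'}\zeta$ is a smooth vector in the analogous closure for $W'$. Differential operators are closable, so it equals $(p_2\cdots p_k\xi)$, where $\xi$ is its constant term. This proves the claim. The resulting relations are identities in $\Omega$.

(b) We use a weak form of the first Kashiwara--Vergne equation, cf.\ \cite{Rou}. There are Lie series $a_1,\dots,a_k$ in free variables $x_1,\dots,x_k$ such that
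\[
e^{x_1+\dots+x_k}=\prod_{t=1}^k\exp\big(e^{\ad a_t}x_t\big).
\]
They are constructed degree by degree, since a homogeneous Lie polynomial of degree $n\geq2$ has the form $\sum[b_t,x_t]$. For $k=2$ we may take both $a_t$ in the ideal generated by $x_1$. Indeed, the error at each step lies in this ideal, and its part linear in $x_1$ is a multiple of $(\ad x_2)^{n-1}x_1$.

Substitute $x_t=iZ_t$. By invariance of $Z$, the adjoint action of $\g$ on the coefficients of $e^{iZ_t}$ is given by degree-preserving operators on the $t$-th factor of $W$. Expanding $e^{\ad a_t}$, we obtain
\[
e^{i(Z_1+\dots+Z_k)}=T\big(e^{iZ_1}\cdots e^{iZ_k}\big)
\]
with $T$ as stated. Applying $\lambda$ to the left side gives the symmetrization of the zero polynomial. Now use (a).
\end{proof}

Let $Y\subset\prod_{j=1}^m\mathbb P(\Lambda_j)$ be the closure of the set of tuples of truncations of $e^{\xi(Z)}$, $\xi\in\g_\C^*$. The Zariski closure and the ordinary closure agree. The two-forms $\xi(Z)$ are closed for the Chevalley--Eilenberg differential $d$.

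\begin{lemma}\label{lem_classical}
Let $(y_j)\in Y$, with $y_m$ homogeneous of degree $2r$. Then $y_j$ is homogeneous of degree $2j$ for $j\leq r$, and $y_j=y_m$ for $j\geq r$. The line $y_m$ is spanned by a decomposable form, whose kernel $\q$ is a subalgebra. If $\fs\subset\g$ is semisimple and fixes all the lines $y_j$, then $\fs\subset\q$.
\end{lemma}

\begin{proof}
The point is a limit along a sequence of closed two-forms $\sum s_if_{2i-1}\wedge f_{2i}$, written in unitary bases with $s_1\geq s_2\geq\dots\geq0$. Passing to a subsequence, we may assume that the bases converge, as do the ratios $s_{i+1}/s_i$ for $i\leq r$. The hypothesis says that $s_r\to\infty$ (if $r>0$) and $s_{r+1}\to0$. This gives the statements about the $y_j$.

Call $t\leq r$ a gap if $t=0$ or $s_{t+1}/s_t\to0$. Then $r$ is a gap. At a gap, $y_t$ is spanned by $\beta_t=f_1\wedge\dots\wedge f_{2t}$, formed from the limit basis ($\beta_0=1$). This form is closed, so its kernel $\q_t$ is a subalgebra. If $t<r$, then $y_{t+1}$ is spanned by $\beta_t\wedge\omega$, where $\omega$ is a two-form on $\q_t$ whose kernel is $\q_{t'}$ for the next gap $t'$. Since $\beta_t$ and $\beta_t\wedge\omega$ are closed, $\omega$ is closed on $\q_t$.

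Suppose $\fs\subset\q_t$. As $\fs$ has no nonzero characters, it fixes $\beta_t$ and $\beta_t\wedge\omega$, and hence $\omega$. By Cartan's formula, $\omega(x,\cdot)$ is closed for $x\in\fs$, so it vanishes on $[\q_t,\q_t]$. For $x,x'\in\fs$ and $x''\in\q_t$, invariance now gives
\[
\omega([x',x],x'')=-\omega(x,[x',x''])=0.
\]
Thus $\fs=[\fs,\fs]\subset\q_{t'}$. We conclude by induction over the gaps.
\end{proof}

\begin{lemma}\label{lem_position}
In an irreducible representation $\sigma$ of $\Theta^+$ on $\cH$, let $2d_j$ be the lowest degree in which $\Gamma_j$ has a nonzero component. These components are dense in $y_j\otimes\cH$ for a real line $y_j\subset\Lambda^{2d_j}$, and $(y_j)\in Y$.
\end{lemma}

\begin{proof}
By \eqref{eq_rel}, the closure of the space of these components is invariant under $\Theta^+$. So it equals $y_j\otimes\cH$ for a subspace $y_j$, which is nonzero by Lemma \ref{lem_nonzero}.

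The number $d_j$ does not change if we compose $\sigma$ with an element of $L$. So $\sigma$ kills the rows of $e_j$ of degree $<2d_j$, together with all their derivatives. By induction on $k$, the range of $E_W$ has no component whose degree in the $t$-th factor is $<2d_{j_t}$. By the same induction, its components of lowest multidegree are dense in $y_{j_1}\otimes\dots\otimes y_{j_k}\otimes\cH$.

The space of functionals $\lambda$ in Lemma \ref{lem_transfer}(b) is graded by total degree, as we may rescale $\xi$. On the range of $E_W$, the operator $T$ does not change the component of lowest total degree. So every such $\lambda$ kills $y_{j_1}\otimes\dots\otimes y_{j_k}$. Antisymmetric $\lambda$ show that $\dim y_j=1$, and general $\lambda$ show that $(y_j)\in Y$. Finally, \eqref{eq_sym} with $|p|=|q|=2d_j$ shows that $y_j$ is real.
\end{proof}

Let $I_r\subset\Theta^+$ be the ideal generated by the entries of $e_j$ in rows of degree $<2j$, for all $j\leq r$. These ideals are $L$-invariant, $I_0=0$ and $I_m=\Theta^+$. The irreducible representations of $I_{r+1}/I_r$ are those with $d_j=\min(j,r)$.

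Modulo $I_r$ we have $\widehat be_j=be_j$ for $j\leq r$. So the entries of these $e_j$ are central, by \eqref{eq_rel}. They make $I_{r+1}/I_r$ an $L$-algebra over
\[
Y_r=\{(y_1,\dots,y_r)\mid y_j\subset\Lambda^{2j}\text{ a real line},\ (y_1,\dots,y_r,y_r,\dots,y_r)\in Y\}.
\]
Here $y_0=\C1$ and $Y_0$ is a point.

Fix $z\in Y_r$, with stabilizer $N$. Let $\cP$ be the fibre of $\Theta^+/I_r$ at $z$, and let $\cQ\subset\cP$ be the image of $I_{r+1}$. We assume $\cQ\neq0$. Let $\beta$ be a real unit vector in $y_r$, let $\q\subset\g$ be its kernel, and put $\h=[\q,\q]$.

We identify $\beta\wedge\Lambda$ with $\Lambda^{\mathrm{ev}}\q_\C^*$. Multiplication by $Z$ then becomes multiplication by the bracket of $\q$, which has coefficients in $\h$. For $w\in\Gamma_j$, $j>r$, we write $\beta\otimes w_0$ for its component of degree $2r$.

\begin{lemma}\label{lem_graph}
In an irreducible representation of $\cQ$, and for $j>r$, we have $\Gamma_j\subset(\beta\wedge\Lambda_j)\otimes\cH$. A vector $w\in\Gamma_j$ is determined by $w_0$. Moreover $\ad\h\subset\mathfrak n$.
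\end{lemma}

\begin{proof}
Let $f_a$ be a basis of $\g^*$ and $\iota_a$ the contractions with the dual basis. The operator $\sum_a(\iota_a\otimes f_a\wedge+f_a\wedge\otimes\,\iota_a)$ kills $e^\omega\otimes e^\omega$ for every two-form $\omega$. Apply Lemma \ref{lem_transfer}(b) with $W=\Lambda\otimes\Lambda$, and take the part of degree $2r-1$ in the first factor. The vectors in the range of $E_W$ have no components of first degree $<2r$. Their components of first degree $2r$ are dense in $\beta\otimes\Gamma$, and $T$ does not change them. So
\[
\sum_a\iota_a\beta\otimes(f_a\wedge w)=0\qquad(w\in\Gamma).
\]
As $\beta$ is decomposable, this gives $\Gamma\subset(\beta\wedge\Lambda)\otimes\cH$.

Next take $W=\Lambda_j\otimes\Lambda$, a vector $w\in\Gamma_j$ and a basis element $y$. Put $w'=E_W(w\otimes y)$. Let $|q|=2r$. By \eqref{eq_comm} and Lemma \ref{lem_transfer}(a), $w'_{p,q}=w'_{q,p}$, since the remaining terms have second degree $<2r$. For $x=\sum_q\beta_qe_{qy}$, this says
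\[
\widehat x\,w=\text{the truncation of }e(y\otimes w_0).
\]
So for every smooth $b$, the vector $\widehat{xb}\,w$ lies in $(\beta\wedge\Lambda_j)\otimes\cH$, and it vanishes if $w_0=0$. By irreducibility, no nonzero vector of $\cH$ is killed by all the operators $xb$. Apply this to the lowest nonzero component of $w$ modulo the ideal $\beta\wedge\Lambda_j$: we get the first assertion. Apply it to the lowest nonzero component of $w$ itself: we get the second.

Finally, let $b$ be an entry of $e_j$ with $j\leq r$, so that $b$ acts as a scalar. For $w\in\Gamma_{r+1}$, the vector $(\widehat b-b)w\in\Gamma_{r+1}$ has no component of degree $2r$, so it is zero. Hence $\delta_xb$ acts as $0$ for $x\in\h$. These $b$ are coordinates on $Y_r$, so $\ad x$ fixes $z$.
\end{proof}

Let $H\subset N$ be the connected subgroup with Lie algebra $\ad\h$. It is normal. Its Lie algebra is a derived algebra, so it is algebraic and has nilpotent radical. In particular $H$ is closed. By \eqref{eq_L}, a Levi subalgebra of $\mathfrak n$ has the form $\ad\fs$ with $\fs\subset\g$ semisimple. By Lemma \ref{lem_classical}, $\fs\subset\q$, so $\fs\subset\h$. Hence $N/H$ has solvable identity component and finitely many components. It is therefore amenable.

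For $p\in\Lambda^2\q$ let $[p]\in\h$ be its image under the bracket. Let $\widetilde\h$ be the quotient of $\Lambda^2\q$ by the span of the elements $[p]\cdot p$. The formula $[p,q]=[p]\cdot q$ makes it a Lie algebra. Let $\widetilde H$ be its simply connected group. The adjoint action of $\widetilde H$ factors through $H$, so the kernel $C$ of $\widetilde H\to H$ is central. The group $N$ acts naturally on $\widetilde H$. This proves Lemma \ref{lem_tech}(a).

Let $\cP^\infty$ be the algebra of $H$-smooth elements of $\cP$. On $\beta\wedge\Lambda$, the operator $\widehat b$ involves only derivations from $\h$. By density, \eqref{eq_rel} therefore holds for all $b\in\cP^\infty$ in representations of $\cQ$.

\begin{lemma}\label{lem_group}
There is a strictly continuous unitary representation $u$ of $\widetilde H$ in the multipliers of $\cQ$, determined by $e_{r+1}$, which implements the action of $H$. It satisfies $n\cdot u_k=u_{n(k)}$ for $n\in N$, and $u(\phi)\in\cQ$ for $\phi\in C_c^\infty(\widetilde H)$.
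\end{lemma}

\begin{proof}
By Lemma \ref{lem_graph}, the Hilbert module $e_{r+1}(\Lambda_{r+1}\otimes\cQ)$ is the graph of an operator $R$. Its components $R_p$, $p\in\Lambda^2\q$, are partially defined operators on $\cQ$. By \eqref{eq_sym}, $R_p$ differs from a symmetric operator by a scalar. So we can write $R_p=i(\ell_p+c_p)$, with $\ell_p$ skew-symmetric and $c_p$ real. The graph is $N$-invariant, so $p\mapsto\ell_p$ is $N$-equivariant. Relation \eqref{eq_rel} says that $\cP^\infty$ preserves the domain and that
\begin{equation}\label{eq_inner}
\ell_pb=b\ell_p+\delta_{[p]}b\qquad(b\in\cP^\infty).
\end{equation}

Let $a\in\cP^\infty$ be the $(\beta,\beta)$ entry of $e_{r+1}$. It generates $\cQ$ as an ideal. Let $\cD$ be the ideal of $\cP^\infty$ generated by the $f(a)$ with $f\in C_c^\infty((0,1])$. It is dense in $\cQ$. It is invariant under the derivations, as each such $f$ is a product of two others. It lies in the domain of $R$ and is invariant under $\ell_p$: each $f(a)$ is $a$ times an element of the same form, and $R_pa$ is a combination of entries of $e_{r+1}$.

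For $x,y\in\cD$, \eqref{eq_inner} gives $(\ell_px-\delta_{[p]}x)y=x\,\ell_py$. Applying this to $\ell_qx$ and to $x$, we find
\[
(\ell_p\ell_qx-\delta_{[p]}\ell_qx)y=\ell_q(x\,\ell_py)=(\ell_q\ell_px-\ell_q\delta_{[p]}x)y.
\]
Hence $[\ell_p,\ell_q]=[\delta_{[p]},\ell_q]=\ell_{[p]\cdot q}$ on $\cD$, by equivariance. So $\ell$ is a representation of $\widetilde\h$ on $\cD$.

Let $p$ run over an orthonormal basis, and put $\Delta=1+\sum c_p^2-\sum\ell_p^2$. On $\cD$ this equals $1+\sum R_p^*R_p$. Since $e_{r+1}$ is the graph projection, $\Delta ax=x$ for $x\in\cD$. Thus $\Delta$ is essentially self-adjoint in every nondegenerate representation of $\cQ$. By Nelson's theorem \cite{Nel}, in each such representation the $\ell_p$ are essentially skew-adjoint and integrate to a representation $u$ of $\widetilde H$.

It follows that no state of $\cQ$ vanishes on one of the right ideals $(\ell_p\pm1)\cD\cQ$, so these are dense. The closures of the $\ell_p$ are therefore regular, and their unitary groups are strictly continuous groups of multipliers. Hence so is $u$. Covariance follows from \eqref{eq_inner}, and equivariance from that of $\ell$. Finally, $u(\phi)=a\,u(\Delta\phi)\in\cQ$.
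\end{proof}

Let $\widetilde Z\in\Lambda^2\q^*\otimes\widetilde\h$ be the tautological element. For a unitary representation $u$ of $\widetilde H$ on $\cH$, put $U=\exp(i\,du(\widetilde Z))$, acting on $\Lambda^{\mathrm{ev}}\q_\C^*\otimes\cH^\infty$. If $u$ implements the action on $b$, then $\widehat b=UbU^{-1}$ on this space.

\begin{lemma}\label{lem_param}
There is a continuous $N$-map $v\colon\Prim\cQ\to V=\Lambda^{\mathrm{ev}}\q_\C^*$ with the following property. In every nondegenerate representation of a fibre $\cQ_{v,\chi}$,
\begin{equation}\label{eq_model}
\Gamma_j=y_j\otimes\cH\quad(j\leq r),\qquad
\Gamma_j=\overline{\beta\wedge U(v\otimes\cH^\infty)}\subset\Lambda_j\otimes\cH\quad(j>r).
\end{equation}
The integrated map $A^+\rtimes\widetilde H\to\cQ_{v,\chi}$ is onto.
\end{lemma}

\begin{proof}
Let $\phi_n$ be a rescaled bump function in exponential coordinates on $\widetilde H$. The derivatives of the measures $\phi_n$ under conjugation have bounded mass, integral zero and shrinking support. So $\widehat{u(\phi_n)}\to1$ strongly. Hence the smooth vectors $\Gamma_j^\infty$ are dense in $\Gamma_j$.

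Take an irreducible representation and $j>r$. The space $U^{-1}\Gamma_j^\infty$ is invariant under $\cP^\infty$, so its closure is $V_j\otimes\cH$ for a nonzero subspace $V_j$. For $\phi\in C_c^\infty(\widetilde H)$, the bounded operator $Uu(\phi)$ maps $V_j\otimes\cH$ into $\Gamma_j$. By Lemma \ref{lem_graph}, $V_j$ is spanned by one vector with constant term $1$. This vector is the truncation of the one for $j=m$, which we call $v$. We obtain
\begin{equation}\label{eq_v}
(1-e_j)\,U(v\otimes u(\phi))=0,\qquad
U^{-1}\widehat{u(\phi)}\,w=v\otimes u(\phi)w_0\quad(w\in\Gamma_j).
\end{equation}

Take $w$ in the second identity to be the image of a vector under a column of $e$. It then reads $\sigma(x')=v(\sigma)\otimes\sigma(x)$ for fixed $x\in\cQ$ and $x'\in V\otimes\cQ$. For each $\sigma$, one of these $x$ has $\sigma(x)\neq0$. So $v$ is a continuous function on $\Prim\cQ$. It is equivariant by construction.

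The identities \eqref{eq_v} hold in all irreducible representations of $\cQ_{v,\chi}$, and hence in all representations. With the mollifiers $\phi_n$ they give \eqref{eq_model}. In particular, the entries of every $e_j$ lie in $u(\widetilde H)''$. So the image of $A^+\rtimes\widetilde H$ is weakly dense in the universal representation of $\cQ_{v,\chi}$. By the Hahn--Banach theorem it is the whole algebra.
\end{proof}

It remains to see that the fibres have enough representations.

\begin{lemma}\label{lem_tensor}
Let $\Gamma_j$ be the subspaces of a representation of $\Omega$ on $\cH$, and let $\tau$ be a unitary representation of $\widetilde G$ on $\cH_\tau$. Then the closures $\Gamma_j'$ of $\exp(i\,d\tau(Z))(\Gamma_j\otimes\cH_\tau^\infty)$ define a representation of $\Omega$ on $\cH\otimes\cH_\tau$.
\end{lemma}

\begin{proof}
Every representation of $\Omega$ is contained in an ultrapower of one given by a unitary representation $\pi$ of $\widetilde G$. So we may assume that $\cH$ is such an ultrapower. Let $\Gamma_j''$ be the subspaces for the ultrapower of $\pi\otimes\tau$, and let $P$ be the projection of that ultrapower onto $\cH\otimes\cH_\tau$. Clearly $\Gamma_j'\subset\Gamma_j''$.

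Let $k=|\xi\rangle\langle\xi'|$ with $\xi,\xi'\in\cH_\tau^\infty$. Then $\widehat k=e^{i\,d\tau(Z)}ke^{-i\,d\tau(Z)}$. The bounded operator $\langle\xi'|e^{-i\,d\tau(Z)}$ maps $\Gamma_j''$ into $\Gamma_j$, as one checks on tensor products of smooth vectors of $\pi$ and $\tau$. So $\widehat k\,\Gamma_j''\subset\Gamma_j'$.

Smoothing an asymptotically invariant approximate unit of $\cK(\cH_\tau)$, we find one made of finite sums $k_n$ of such operators, with $\|\widehat k_n-k_n\|\to0$. In the limit, $P\Gamma_j''\subset\Gamma_j'\subset\Gamma_j''$. So $P$ commutes with $\Omega$, and the subrepresentation on its range has the subspaces $\Gamma_j'$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_tech}]
Apply the above to the algebra $A\otimes B$, and intersect the ideals $I_r$ with $\Theta(A\otimes B)$. The fibre $M$ is the ideal of $\cQ$ generated by $A\otimes B$. We have proved (a), and Lemma \ref{lem_group} gives (b). Lemma \ref{lem_param} gives the map in (c), and shows that the summand of $(A\otimes B)\rtimes H_\chi$ maps onto $M_{v,\chi}$. We must prove that this map is injective when $M_{v,\chi}\neq0$.

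Take a nonzero representation of $M_{v,\chi}$. It gives a representation of $\Omega$ of the form \eqref{eq_model}, for some $u$ with central character $\chi$. Let $\tau$ be the regular representation of $L$, pulled back to $\widetilde G$. By Lemma \ref{lem_tensor}, the subspaces \eqref{eq_model} formed with $u\otimes\tau$, and with the same $z$ and $v$, also define a representation of $\Omega$.

Since $H$ is closed in $L$, the representation $u\otimes\tau$ is a multiple of the part of the regular representation of $H_\chi$ on which $\T$ acts by the identity character. By Lemma \ref{lem_param} for $\Omega=\Theta^+(0)$, the fibre of $\Omega$ at $(z,v,\chi)$ is a quotient of $C^*(\widetilde H)$, and $u\otimes\tau$ factors through it. Hence so does every tempered representation $u'$ of $H_\chi$ with this character on $\T$. So for every such $u'$, the subspaces \eqref{eq_model} define a representation of $\Omega$.

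Now let $(\rho,u')$ be any nondegenerate covariant representation of $(A\otimes B,H_\chi)$ in which $\T$ acts by the identity character. The factor $B$ gives an equivariant u.c.p.\ map from $C(X)$, so $u'$ is tempered. It therefore defines a representation of $\Omega$ by \eqref{eq_model}. For smooth $b$ we have $\widehat{\rho(b)}=U\rho(b)U^{-1}$ on $\beta\wedge\Lambda$, so the relations \eqref{eq_rel} hold. We obtain a representation of $M_{v,\chi}$ which gives back $(\rho,u')$. This proves injectivity, and completes the proof of Theorem \ref{thm_main}.
\end{proof}

\end{document}
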